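\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\hh}{\mathfrak h}
\newcommand{\NN}{\mathcal N}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\err}{\mathcal O(L^{-\infty})}

\title{The spectral gap and the fractional index of a lattice Laughlin state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider hard-core bosons on the square lattice in a uniform magnetic field, with the hopping amplitudes of Kapit and Mueller. For all small rational fluxes and an interval of chemical potentials, we prove that the two Laughlin states at filling $1/2$ are the only ground states on the torus, and that the gap above them is uniform in the volume and in the boundary angles. The Hamiltonian is not projected to a band, and both sides of the torus grow. The Hall conductance is $1/2$. On tori with an odd flux per row, we also show that the ground states are topologically ordered and have a half-integer translation index. The gap is derived from a linear program, for which we exhibit a feasible point that can be checked by hand.
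\end{abstract}

\maketitle

\section{Introduction}

Laughlin's explanation of the fractional quantum Hall effect \cite{Laughlin} rests on the claim that repulsion opens a spectral gap in a partially filled Landau level. The consequences of such a gap are well understood \cite{NTW,HM}. In particular, Bachmann, Bols, De Roeck and Fraas \cite{BBDF} attach an index in $\frac1p\Z$ to a lattice system with $p$ gapped ground states, and identify it with the Hall conductance or with the filling. They note that they cannot confirm a non-integer index on a topologically ordered ground space in any model, and that the gap is out of reach for strongly interacting lattice particles in a magnetic field. The lack of examples is pointed out again in \cite{BDF}. Solvable models with fractional charges can be built around lattice gauge fields \cite{LBKS}, but they do not test Laughlin's mechanism.

The results on that mechanism known to us concern continuum particles projected to the lowest Landau level, with Haldane's pseudopotentials \cite{Haldane}. Gaps were first proved for truncated interactions in thin geometries \cite{NWY,WY}; see also \cite{Thin}. Recently, an inequality $H^2\geq\gamma H$ on Fock space gave the gap of the fermionic Laughlin state on the sphere \cite{OpenAI}, and the bosonic Moore--Read state on the sphere was treated in \cite{MR}. The sphere, however, carries neither a topological degeneracy nor boundary angles.

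In this paper we prove the gap for a lattice model on the torus. The model is that of Kapit and Mueller \cite{KM}, a variant of the Harper--Bose--Hubbard model of cold atom physics \cite{SDL} whose ground states are lattice Laughlin states \cite{KL}. Its only interaction is the hard core, so it is a spin-$\frac12$ system with two-body couplings. We obtain the gap on the whole Hilbert space, all particle numbers included, for an interval of chemical potentials. This requires the energy to grow linearly with the number of added particles, which is more than a gap for one added particle \cite{LNWY}. We then compute the Hall conductance and prove topological order.

As in \cite{Knabe,OpenAI}, we start by squaring a frustration-free Hamiltonian. The only negative terms describe a colliding pair together with a third particle, the spectator. We bound them using three facts: the spectator never has relative angular momentum one, symmetrizers are positive, and the local density is at most one unless energy is paid. Combining these is a linear program reminiscent of Delsarte's bound \cite{Delsarte}. The argument also gives the gap for continuum bosons in the plane (Remark~\ref{rem:plane}). We claim no priority for that special case, whose treatment may overlap with the spectator method of \cite{MR}.

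Finally, we state what is not proved. Our threshold on the flux is not explicit. The hopping has Gaussian tails, whereas \cite{BBDF} assumes a finite range; tails cannot be avoided in an exactly flat Chern band \cite{CMST}. We do not prove stability under general perturbations, so the nearest-neighbour Harper model remains open.

\section{Setting}

\subsection{Spatial structure}
Let $\alpha\in(0,1)$ be the flux per plaquette, in units of the flux quantum. We set $a=\sqrt{\pi\alpha}$ and realize the lattice as $\LL=a(\Z+i\Z)\subset\C$. An integer $L$ is \emph{admissible} if it is even and
\[
N:=\alpha L^2/2
\]
is an integer. Let $\ell=aL$, $\Gamma=\ell(\Z+i\Z)$, $\T=\C/\Gamma$ and $\Lambda=\LL/\Gamma$. We write $d$ for the distance on $\T$, and $\mathrm dz$ for the area measure divided by $\pi$.

The magnetic translations
\[
(D_uf)(z)=e^{i\im(z\bar u)}f(z-u)\qquad\text{satisfy}\qquad D_uD_v=e^{-i\im(u\bar v)}D_{u+v}.
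\]
Since $\ell^2=2\pi N$, they restrict to a representation of $\Gamma$. A function on $\C$ or on $\LL$ has \emph{boundary angles} $\theta\in(\mathbb R/2\pi\Z)^2$ if
\begin{equation}\label{bc}
D_\ell f=e^{i\theta_1}f,\qquad D_{i\ell}f=e^{i\theta_2}f.
\end{equation}
We identify such functions on $\LL$ with vectors in $\ell^2(\Lambda)$ by restricting them to an $L\times L$ square. The sides of the square form two \emph{seams} on the torus. Changing the square amounts to an on-site gauge transformation.

\subsection{Hamiltonian}
For $m=m_1+im_2\in\Z+i\Z$, let $\epsilon(m)=(-1)^{m_1+m_2+m_1m_2}$. The hopping operator is
\begin{equation}\label{hop}
(tf)(x)=\sum_{y\in\LL}J(x-y)e^{i\im(x\bar y)}f(y),\qquad J(am)=\epsilon(m)e^{-\frac\pi2(1-\alpha)|m|^2}.
\end{equation}
It commutes with $D_u$ for $u\in\LL$, and so it defines a matrix $t_\theta$ on $\ell^2(\Lambda)$. Each site carries a copy of $\C^2$, with hard-core creation and annihilation operators $S_x^\pm$. The charge and the Hamiltonian are
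\[
Q=\sum_{x\in\Lambda}S^+_xS^-_x,\qquad H_\theta=\sum_{x,y\in\Lambda}t_\theta(x,y)S_x^+S_y^--\mu Q .
\]

\subsection{Laughlin states}\label{sec:laughlin}
A \emph{Landau function} is an entire function multiplied by $e^{-|z|^2/2}$. Bounded Landau functions $f$, and products $g$ of two of them, obey
\begin{equation}\label{repro}
f(z)=\int_\C k(z,w)f(w)\dd w,\qquad g(z)=2\int_\C k(z,w)^2g(w)\dd w,
\end{equation}
where $k(z,w)=e^{i\im(z\bar w)-|z-w|^2/2}$. Let $\hh$ be the space of Landau functions satisfying \eqref{bc}. Its dimension is $2N$.

A \emph{zero mode} is a symmetric function in $\hh^{\otimes n}$ that vanishes when two arguments coincide. We use the classical description of these functions \cite{HR}. There are no zero modes with $n>N$, and those with $n=N$ are
\begin{equation}\label{laughlin}
\Psi_f=f\Big(\frac{z_1+\dots+z_N}{\sqrt N}\Big)\prod_{i<j}\sigma_\Gamma(z_i-z_j)^2\,e^{-|z_i-z_j|^2/2N}.
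\end{equation}
Here $\sigma_\Gamma$ is the Weierstrass function of $\Gamma$, and $f$ runs through the two-dimensional space of Landau functions with boundary angles $\theta$ for the periods $\Gamma/\sqrt N$. Restricted to the lattice, the $\Psi_f$ are states of $N$ hard-core bosons. We denote by $P_\theta$ the projection onto their span.

\section{The gap theorem}

\begin{thm}\label{thm:gap}
There is $\alpha_0>0$ such that for every rational $\alpha\in(0,\alpha_0)$ there are $\mu_0>0$ and $L_0$ with the following property. For all $\mu\in(0,\mu_0]$, all admissible $L\geq L_0$ and all $\theta$, the projection $P_\theta$ has rank two, and
\[
(H_\theta+\mu N)P_\theta=0,\qquad H_\theta+\mu N\geq\mu(1-P_\theta).
\]
\end{thm}

This is the gap assumption of \cite{BBDF}, with $p=2$ and an exact degeneracy. The Hall conductance, in units of $e^2/h$, is the adiabatic curvature per ground state \cite{NTW},
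\[
\sigma_{\mathrm H}(\theta)=\frac{2\pi i}{2}\Tr\big(P_\theta[\partial_1P_\theta,\partial_2P_\theta]\big).
\]
We orient the torus of angles so that a filled Landau level has conductance $+1$. The symbol $\err$ denotes terms that are smaller than every inverse power of $L$, at fixed $\alpha$ and uniformly in $\theta$.

\begin{thm}\label{thm:hall}
In the setting of Theorem~\ref{thm:gap}:
\begin{enumerate}
\item $\sigma_{\mathrm H}(\theta)=\frac12+\err$ for every $\theta$.
\item Suppose that $\alpha L$ is an odd integer. Then every operator $O$ of norm one that is supported in a square of at most $L/4$ sites per side satisfies
\[
P_\theta OP_\theta=\tfrac12\Tr(P_\theta O)P_\theta+\err .
\]
Moreover, the index \cite{BBDF} of the magnetic translation by one site lies in $\frac12+\Z$.
\end{enumerate}
\end{thm}

For example, (2) applies if $1/\alpha$ is a large even integer and $L$ runs through its odd multiples.

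\section{Proof of Theorem~\ref{thm:gap}}

In this section $\nu\geq0$ is an auxiliary chemical potential. We write $o(1)$ for quantities that tend to zero as $\alpha,\nu,1/\ell\to0$, uniformly in all other variables, and $C$ for absolute constants. We always take $\alpha$, $\nu$ and $1/\ell$ small.

\subsection{Preliminaries}
We need two facts about a single particle. They are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:kernel}
The formula $\|f\|^2=\alpha\sum_{x\in\Lambda}|f(x)|^2$ defines a norm on $\hh$. Its reproducing kernel $K$ satisfies
\begin{equation}\label{K}
|K(z,w)-k(z,w)|\leq o(1)\,e^{-|z-w|/2}\qquad\text{if } w-z\in[-\ell/2,\ell/2]^2 .
\end{equation}
Moreover, $\int_\T|g|^2\dd z\leq2\alpha\sum_{x\in\Lambda}|g(x)|^2$ for every $g$ in the span of products of two elements of $\hh$.
\end{lemma}

In particular, $K(z,z)=1+o(1)$ and $|K(z,w)|\leq Ce^{-d(z,w)/2}$. We equip $\hh$ with this norm and embed it in $\ell^2(\Lambda)$ by $f\mapsto\sqrt\alpha f|_\Lambda$. The projection onto the image has the matrix $\Pi(x,y)=\alpha K(x,y)$.

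\begin{lemma}\label{lem:band}
There is $\Delta=\Delta(\alpha)>0$ such that $t_\theta\Pi=0$ and $t_\theta\geq\Delta(1-\Pi)$.
\end{lemma}

On the bosonic Fock space over $\hh$, let
\[
(b_z\psi)(z_2,\dots,z_n)=\sqrt n\,\psi(z,z_2,\dots,z_n),\qquad z\in\C,
\]
so that $[b_z,b_w^*]=K(z,w)$. We only use vectors with finitely many particles. Set
\[
\NN=\alpha\sum_{x\in\Lambda}b_x^*b_x,\qquad V=\int_\T b_z^{*2}b_z^2\dd z .
\]
These operators commute, and $\ker V$ is spanned by the zero modes. The heart of the proof is the following estimate.

\begin{prop}\label{prop:main}
Let $P^0$ be the projection onto $\ker V$. If $\alpha$, $\nu$ and $1/\ell$ are small enough, then
\[
V-\nu(\NN-N)\geq\tfrac1{50}(1-P^0).
\]
\end{prop}

We prepare its proof with three lemmas. For a unit vector $\chi$, put $h(z)=\|b_z^2\chi\|^2$. Then
\begin{align}
\|b_z\chi\|^2&\leq(1+o(1))\big(1+\tfrac12h(z)\big),\label{one}\\
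\|b_zb_w\chi\|^2&\leq C\big(1+h(z)+h(w)\big),\label{two}\\
h(w)&\leq4\int_\C e^{-|z-w|^2}h(z)\dd z.\label{mean}
\end{align}
The first bound is the inequality $n\leq1+\frac12n(n-1)$ for the occupation number of the mode $b_z/\sqrt{K(z,z)}$. The second follows from the first and from
\[
\|b_zb_w\chi\|^2=\langle b_z^*b_z\chi,b_w^*b_w\chi\rangle-K(z,w)\langle b_z\chi,b_w\chi\rangle,
\]
used also with $z=w$. The third follows from \eqref{repro} and the Cauchy--Schwarz inequality.

By \eqref{one} and \eqref{mean}, $\NN\leq C(\ell^2+V)$. Hence $V-\nu\NN$ has a lowest eigenvalue $e_\nu$, and we define
\[
G:=V-\nu\NN-e_\nu\geq0 .
\]

\begin{lemma}[Density]\label{lem:density}
For every $w$, $\;b_w^*b_w\leq(1+o(1))(1+2G)$.
\end{lemma}

\begin{proof}
We compare a unit vector $\chi$ with the state obtained by removing the particles near $w$. As in Mermin--Wagner arguments, a slowly varying cutoff costs little in two dimensions. For a small $\delta>0$, let
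\[
s(z)=\exp\big(-\delta(1+d(z,w))^\delta\big),\qquad r(z)=\delta^2(1+d(z,w))^{\delta-1}.
\]
Then $|\nabla\log s|\leq r\leq\delta^2$. Integrating along a geodesic, and in polar coordinates, gives
\begin{equation}\label{cutoff}
|s(x)-s(z)|\leq Cs(z)r(z)e^{d(x,z)/4},\qquad\int_\T sr^2\leq2\delta,\qquad\int_\T s\leq C_\delta .
\end{equation}

Consider the operator $M=\Pi(1-s)\Pi$ on $\hh$, which satisfies $0\leq M\leq1$. The second quantization of the isometry $f\mapsto Mf\oplus(1-M^2)^{1/2}f$ maps Fock space into its tensor square, and it intertwines $b_z\otimes1$ with
\[
\tilde b_z=\alpha\sum_{x\in\Lambda}K(z,x)(1-s(x))b_x .
\]
The expectation of $G\otimes1$ in the image of $\chi$ is non-negative. We subtract it from $\langle\chi,G\chi\rangle$ and use $1-M^2\leq2(1-M)$. This gives
\begin{equation}\label{loss}
\langle\chi,G\chi\rangle\geq\int_\T\big(h(z)-\|\tilde b_z^2\chi\|^2\big)\dd z-2\nu\alpha\sum_xs(x)\|b_x\chi\|^2 .
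\end{equation}
Since $b_z=\alpha\sum_xK(z,x)b_x$, the first bound in \eqref{cutoff} yields
\[
\|\tilde b_z^2\chi-(1-s(z))^2b_z^2\chi\|\leq s(z)r(z)R(z),
\]
where $R(z)=C\alpha^2\sum_{x,y}e^{-(d(x,z)+d(y,z))/4}\|b_xb_y\chi\|$. By convexity of the square,
\[
\|\tilde b_z^2\chi\|^2\leq(1-s)h+sr^2R^2 .
\]
By \eqref{two} and \eqref{mean}, $R(z)^2\leq C+C\int_\T e^{-d(z,z')/4}h(z')\dd z'$. As $s(z)\leq s(z')e^{\delta^2d(z,z')}$, it follows that $\int sr^2R^2\leq C\delta+C\delta\int sh$. In the same way, \eqref{one} and \eqref{mean} bound the last term of \eqref{loss} by $\nu C_\delta+C\nu\int sh$. Therefore
\[
(1-C\delta-C\nu)\int_\T sh\leq\langle\chi,G\chi\rangle+C\delta+\nu C_\delta .
\]
The periodization of $e^{-|z-w|^2}$ is at most $(1+C\delta+o(1))s(z)$. So \eqref{mean} gives $h(w)\leq4(1+C\delta+o(1))\int sh$. We insert this in \eqref{one}, and choose first $\delta$ and then $\alpha,\nu,1/\ell$ small.
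\end{proof}

We now fix a vector $\psi$ with a definite number of particles and set
\[
g(z)=b_z^2\psi,\qquad E=\int_\T\|g\|^2\dd z=\langle\psi,V\psi\rangle,\qquad E'=\int_\T\langle g,Gg\rangle\dd z .
\]
For three points we use the orthogonal coordinates
\[
Z=\frac{z_1+z_2+z_3}{\sqrt3},\qquad u=\frac{z_1-z_2}{\sqrt2},\qquad v=\frac{2z_3-z_1-z_2}{\sqrt6}.
\]
Let $\varphi_n(v)=v^ne^{-|v|^2/2}/\sqrt{n!}$. The amplitude of a pair and a spectator is a bounded, vector-valued Landau function of $Z$ and $v$. We expand it as
\begin{equation}\label{expansion}
b_{z_3}\,g\Big(\frac{z_1+z_2}2\Big)=\sqrt2\sum_{n\geq0}F_n(Z)\varphi_n(v),\qquad\rho_n:=\int_{\C/\sqrt3\Gamma}\|F_n\|^2\dd Z .
\end{equation}
All $F_n$ have the same boundary angles for the periods $\sqrt3\Gamma$. Since $\|\varphi_n\|_{L^1}^2\leq C(1+n)$, the numbers $\rho_n\geq0$ grow at most linearly in $n$.

Exchanging $z_1$ and $z_3$ maps $(u,v)$ to $u'=\frac12u+\frac{\sqrt3}2v$ and $v'=\frac{\sqrt3}2u-\frac12v$. Let $\beta_{jn}$ be the coefficient of $u^jv^n$ in $u'^jv'^n$. MacMahon's master theorem gives $\sum\beta_{jn}\xi^j\zeta^n=(1-\xi/2+\zeta/2-\xi\zeta)^{-1}$, that is,
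\begin{equation}\label{gen}
\sum_n\beta_{jn}\zeta^n=\frac2{2+\zeta}\Big(\frac{1+2\zeta}{2+\zeta}\Big)^j .
\end{equation}
Cauchy's estimate on $|\zeta|=1.1$ shows that $|\beta_{jn}|\leq3(4/3)^j(1.1)^{-n}$. Finally, let
\[
B_{nm}=\binom mn\Big(\frac13\Big)^n\Big(\frac23\Big)^{m-n}.
\]

\begin{lemma}[Three-body estimates]\label{lem:three}
\leavevmode
\begin{enumerate}
\item $\rho_1=0$.
\item For every $m\geq0$, $\;\frac23\sum_nB_{nm}\rho_n\leq(1+o(1))(E+2E')$.
\item For a fixed sequence $0\leq\omega_j\leq C(3/5)^j$,
\[
\sum_{j,n}\omega_j\beta_{jn}\rho_n\geq-\Big(\sum_j\omega_j+o(1)\Big)E .
\]
\item $\langle V\psi,G\psi\rangle=E+E'+2\sum_n(-\frac12)^n\rho_n+o(1)(E+E')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The vector $F_1$ is proportional to the derivative of the holomorphic part of $\psi$ in the direction $(-1,-1,2)$, taken at $z_1=z_2=z_3$. This derivative vanishes by symmetry.

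(2) Let $\nabla_Z=\partial_Z-\bar Z/2$. It commutes with magnetic translations, $\nabla^*$ annihilates Landau functions, and $[\nabla^*,\nabla]=1$. Hence the maps $\nabla^m/\sqrt{m!}$ are isometries with mutually orthogonal ranges on the Landau functions of a torus, in the continuum $L^2$ norm.

We regard $g$ as a Landau function of $Y=\sqrt2z$ and put $g_m=\nabla_Y^mg/\sqrt{m!}$. The isometry property, applied to $g$ and to $G^{1/2}g$, gives
\[
\int_\T\|g_m\|^2\dd z=E,\qquad\int_\T\langle g_m,Gg_m\rangle\dd z=E' .
\]
In \eqref{expansion}, $\nabla_Y=\sqrt{2/3}\,\nabla_Z-\sqrt{1/3}\,\nabla_v$. We apply its $m$-th power and set $v=0$:
\[
b_zg_m(z)=\sqrt2\sum_{n\leq m}(-1)^n\sqrt{B_{nm}}\;\frac{\nabla^{m-n}F_n}{\sqrt{(m-n)!}}(\sqrt3z).
\]
Thus $\int_\T\|b_zg_m(z)\|^2\dd z=\frac23\sum_nB_{nm}\rho_n$. Lemma~\ref{lem:density} bounds the left side.

(3) We split the pair into two particles with relative angular momentum $j$, and put one of them back among the spectators. Let
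\[
\eta_j(z_1,z_2)=2^{-1/2}\varphi_j(u)\,g\Big(\frac{z_1+z_2}2\Big).
\]
By the commutation relations,
\begin{equation}\label{square}
0\leq\int_\T\Big\|\int_\C b_{z_1}^*\eta_j(z_1,z_2)\dd z_1\Big\|^2\dd z_2=E_j+X_j,
\end{equation}
where
\begin{align*}
E_j&=\int K(z_1,z_3)\,\langle\eta_j(z_1,z_2),\eta_j(z_3,z_2)\rangle,\\
X_j&=\int\langle b_{z_3}\eta_j(z_1,z_2),b_{z_1}\eta_j(z_3,z_2)\rangle .
\end{align*}
Both integrands are invariant under simultaneous translation by $\Gamma$, and the integrals run over $\C^3/\Gamma$. They converge absolutely because of the factor $|\varphi_j(u)\varphi_j(u')|$. We may therefore use any fundamental domain.

To compute $X_j$, we fix $Z$, insert \eqref{expansion} and integrate over a ball in $(u,v)$. Terms of different degrees are orthogonal there. As the radius tends to infinity, dominated convergence gives
\begin{equation}\label{X}
X_j=\sum_n\beta_{jn}\rho_n .
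\end{equation}

If $K$ is replaced by $k$, then $E_j$ becomes $\int_{\C^2/\Gamma}\|\eta_j\|^2=E$, by \eqref{repro}. By \eqref{K}, $|K-k|(z_1,z_3)\leq\varepsilon(u-u')$ for a function $\varepsilon\leq C$ that tends to zero pointwise as $\alpha,1/\ell\to0$. The Cauchy--Schwarz inequality in $z_2$, at fixed $u$ and $u'$, shows that
\[
|E_j-E|\leq2E\iint\varepsilon(u-u')|\varphi_j(u)\varphi_j(u')|\dd u\dd u' .
\]
Since $\sum_j\omega_j\|\varphi_j\|_{L^1}^2<\infty$, dominated convergence gives $\sum_j\omega_j|E_j-E|=o(1)E$. We now multiply \eqref{square} by $\omega_j$ and sum. The double series converges absolutely by the bound on $\beta_{jn}$.

(4) Commuting $b_z^2$ through $G$, we find
\begin{align*}
\langle V\psi,G\psi\rangle=E'-2\nu E&+2\iint_{\T^2}K(z,w)^2\langle g(z),g(w)\rangle\\
&+4\iint_{\T^2}K(z,w)\langle b_wg(z),b_zg(w)\rangle .
\end{align*}
We take $w-z\in[-\ell/2,\ell/2]^2$, replace $K$ by $k$, and then extend the $w$-integral to $\C$. By \eqref{K} and Lemma~\ref{lem:density}, the error is at most
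\[
o(1)\int_\T\int_\C e^{-|z-w|/2}\big(\|g(z)\|^2+\|b_wg(z)\|^2\big)\dd w\dd z=o(1)(E+E').
\]
The first integral term becomes $E$, by \eqref{repro}. For the second, note that
\[
\eta_0(z_1,z_2)=\sqrt2\int_\C k(z_1,z)k(z_2,z)g(z)\dd z .
\]
We insert this twice in $X_0$ and integrate out $z_1,z_2,z_3$ with \eqref{repro}. The result is
\[
X_0=2\int_\T\int_\C k(z,w)\langle b_wg(z),b_zg(w)\rangle\dd w\dd z .
\]
So the second integral term becomes $2X_0$. We conclude by \eqref{X} and $\beta_{0n}=(-\frac12)^n$.
\end{proof}

It remains to combine (2) and (3) so that they dominate the alternating series in (4), at a total cost below one.

\begin{lemma}[A feasible point]\label{lem:lp}
There are $0\leq\omega_j\leq C(3/5)^j$ and $\tau_m\geq0$ with
\[
\sum_j\omega_j=\frac{402}{650},\qquad\sum_m\tau_m=\frac3{10}+\frac{29}{512},
\]
such that for all $n\neq1$,
\begin{equation}\label{lp}
\sum_j\omega_j\beta_{jn}-\frac23\sum_m\tau_mB_{nm}\leq2\Big(-\frac12\Big)^n .
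\end{equation}
\end{lemma}

\begin{proof}
Let $\omega_j=2^{-j}\mathcal P(j)/650$, where
\[
\mathcal P(j)=\tfrac1{1152}\,j(j-1)(j-6)(j-7)(j-10)(j-11)(j-20)(j-21).
\]
The roots come in consecutive pairs, so $\mathcal P\geq0$ on the integers. Its values at $j=2,\dots,8$ are $855,1071,714,250,0,0,91$. Hence $\mathcal P(j)=\sum_{i=2}^8p_i\binom ji$ with
\[
(p_2,\dots,p_8)=(855,-1494,1560,-1160,615,-210,35).
\]
As $\sum_ip_i=201$ and $\sum_j2^{-j}\binom ji=2$, the $\omega_j$ have the stated sum. By \eqref{gen},
\[
\sum_{j,n}2^{-j}\binom ji\beta_{jn}\zeta^n=\frac43\Big(\frac{1+2\zeta}3\Big)^i .
\]
Therefore
\[
\Omega_n:=\sum_j\omega_j\beta_{jn}=\frac{2^{n+2}I_n}{650\cdot3^9},\qquad I_n=\sum_ip_i\binom in3^{8-i},
\]
and $\Omega_n=0$ for $n\geq9$.

Let $\tau_{10}=\frac3{10}$, let $\tau_{3n}=\frac94n2^{-n}$ for odd $n\geq9$, and let all other $\tau_m$ vanish. The second group sums to $\frac{29}{512}$. For $n\leq8$, inequality \eqref{lp} follows from this table, whose third column is rounded upwards.
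\[
\begin{array}{c|r|r|r}
n&I_n&\Omega_n-\frac15B_{n,10}&2(-\frac12)^n\\ \hline
0&360233&0.1092&2\\
2&49904&0.0234&0.5\\
3&-80192&-0.2525&-0.25\\
4&33185&0.1205&0.125\\
5&-9380&-0.1211&-0.0625\\
6&2105&0.0308&0.03125\\
7&-350&-0.0172&-0.015625\\
8&35&0.0022&0.0078125
\end{array}
\]
For even $n\geq10$ there is nothing to prove. For odd $n\geq9$ it suffices that $nB_{n,3n}\geq\frac43$. This holds because $9B_{9,27}>1.4$ and
\[
\frac{B_{n+1,3n+3}}{B_{n,3n}}=\frac{(n+\frac13)(n+\frac23)}{(n+\frac12)(n+1)}\geq\frac n{n+1}.\qedhere
\]
\end{proof}

\subsection{The main argument}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We multiply \eqref{lp} by $\rho_n$, sum over $n$, and use the four parts of Lemma~\ref{lem:three}:
\[
\langle V\psi,G\psi\rangle\geq\Big(1-\sum\omega_j-\sum\tau_m-o(1)\Big)E+\Big(1-2\sum\tau_m-o(1)\Big)E' .
\]
Here $\sum\omega_j+\sum\tau_m<0.976$ and $2\sum\tau_m<0.72$. Hence $VG\geq V/50$. Since $V$ and $G$ commute, $G\geq\frac1{50}(1-P^0)$.

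In particular, the lowest eigenvalue $e_\nu$ of $V-\nu\NN$ is attained on zero modes. Their maximal particle number is $N$, so $e_\nu=-\nu N$. This is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We embed the spin system in the bosonic Fock space over $\ell^2(\Lambda)=\hh\oplus\hh^\perp$, with site annihilators $c_x$. Its image is the hard-core subspace, defined by $c_x^2\psi=0$ for all $x$. Write $c_x=\sqrt\alpha\,b_x+c_x^\perp$, where $\sqrt\alpha\,b_x=\sum_y\Pi(x,y)c_y$, and let $\NN^\perp=\sum_xc_x^{\perp*}c_x^\perp$. Then $Q=\NN+\NN^\perp$.

Let $\psi$ be hard-core. By Lemma~\ref{lem:band},
\[
\langle\psi,(H_\theta+\mu Q)\psi\rangle\geq\Delta\langle\psi,\NN^\perp\psi\rangle .
\]
Furthermore, $c_x^2\psi=0$ can be written as
\[
\alpha b_x^2\psi=-(c_x+\sqrt\alpha\,b_x)c_x^\perp\psi .
\]
Each $c_y$ acts as a contraction on the hard-core subspace, and $\sum_y|\Pi(x,y)|\leq C$. Thus $\alpha\|b_x^2\psi\|\leq C\|c_x^\perp\psi\|$. The last part of Lemma~\ref{lem:kernel} now gives $\langle\psi,V\psi\rangle\leq C\alpha^{-1}\langle\psi,\NN^\perp\psi\rangle$.

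So $H_\theta+\mu Q$ dominates a positive multiple of $V+\NN^\perp$, as a form on hard-core vectors. The operators $V$ and $\NN^\perp$ commute. Their common kernel consists of the zero modes, which are hard-core and are annihilated by $H_\theta+\mu Q$. We apply Proposition~\ref{prop:main} with $\nu=0$ and with a fixed small $\nu>0$. This gives $\gamma=\gamma(\alpha)>0$ such that
\[
H_\theta+\mu Q\geq\gamma(1-P^0),\qquad H_\theta+\mu Q\geq\gamma(Q-N),
\]
where $P^0$ is now the projection onto the zero modes in the spin system.

Let $0<\mu\leq\mu_0:=\gamma/2$ and write $H_\theta+\mu N=(H_\theta+\mu Q)-\mu(Q-N)$. In the sectors $Q<N$ this operator is at least $\mu$. In the sectors $Q>N$ it is at least $\gamma-\mu\geq\mu$. In the sector $Q=N$ it vanishes on the range of $P_\theta$ and is at least $\gamma$ on its complement. Finally, restriction to the lattice is injective by Lemma~\ref{lem:kernel}, so $P_\theta$ has rank two.
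\end{proof}

\begin{rem}\label{rem:plane}
For continuum bosons in the lowest Landau level of the plane, take $K=k$ and $\nu=0$, and integrate over $\C$ instead of $\T$. Lemma~\ref{lem:density} then follows directly from \eqref{one} and \eqref{mean}, and all error terms vanish. We obtain $V^2\geq V/50$ for every particle number. This is the gap of the rapidly rotating Bose gas discussed in \cite{LS}.
\end{rem}

\section{Hall conductance, topological order and the index}

We now prove Theorem~\ref{thm:hall}. We fix $\alpha$ and $\mu$, and measure distances in lattice spacings.

\subsection{Flux threading}
By Theorem~\ref{thm:gap}, $P_\theta$ is a smooth family of uniformly gapped spectral projections. Hence \cite{BMNS}
\[
\partial_jP_\theta=i[A_j,P_\theta],\qquad A_j=\int_{\mathbb R} W(t)\,e^{itH_\theta}(\partial_jH_\theta)e^{-itH_\theta}\,dt,
\]
for a fixed bounded real function $W$ that decays faster than every power. The operator $\partial_jH_\theta$ consists of the hops that cross the $j$-th seam. The interaction has Gaussian decay, so the Lieb--Robinson bound holds. It gives $\|[A_j,O]\|=\|O\|\err$ for every $O$ supported at distance at least $L/4$ from both seams.

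If such an $O$ is independent of $\theta$, cyclicity of the trace gives, for $n=1,2$,
\begin{equation}\label{flat}
\partial_j\Tr\big((P_\theta O)^n\big)=in\Tr\big(P_\theta[O,A_j](P_\theta O)^{n-1}\big)=\|O\|^n\,\err .
\end{equation}

\subsection{The Hall conductance}
The Jastrow factor in \eqref{laughlin} does not depend on $\theta$. So $f\mapsto\Psi_f$ is an isomorphism from the bundle of one-particle lowest Landau levels over the torus of angles onto the ground state bundle. The former has Chern number one \cite{TKNN,NTW}. Therefore the average of $\sigma_{\mathrm H}$ over $\theta$ is exactly $\frac12$.

To remove the average, we follow \cite{BBDF18}. We have
\[
\Tr\big(P_\theta[\partial_1P_\theta,\partial_2P_\theta]\big)=\Tr\big(P_\theta[A_1,A_2]\big).
\]
By the Lieb--Robinson bound, and up to $\err$, the commutator $[A_1,A_2]$ is supported within $L/4$ of the point where the seams cross, and it is determined by the terms of $H_\theta$ and $\partial_jH_\theta$ in that region.

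Now pass to the square centred at the crossing point. After this gauge transformation, the terms in question are independent of $\theta$, apart from hops of length at least $L/2$, which are negligible. So $[A_1,A_2]$ becomes, up to $\err$, a $\theta$-independent operator of polynomially bounded norm, supported at distance $L/4$ from the new seams. By \eqref{flat} with $n=1$, $\sigma_{\mathrm H}$ is constant up to $\err$. This proves (1).

\subsection{Topological order and the translation index}
Let $\alpha L$ be an odd integer. Then $D_a$ and $D_{ia}$ preserve \eqref{bc}. Their second quantizations $T_1,T_2$ commute with $H_\theta$ and are continuous on the torus of angles. On the ground space,
\[
T_1T_2=e^{2\pi i\alpha N}T_2T_1=-T_2T_1,\qquad T_j^L=e^{iN\theta_j},
\]
because $2\alpha N=(\alpha L)^2$ is odd. The ground space is two-dimensional. Hence each $U\in\{T_1,T_2,T_1T_2\}$ acts on it as a phase times a Pauli matrix, and $U^2$ acts as a scalar $\lambda_U(\theta)$.

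Since $\lambda_{T_j}^{L/2}=e^{iN\theta_j}$, the phase $\lambda_{T_j}$ winds $2N/L=\alpha L$ times along $\theta_j$ and is constant in the other angle. Also $\lambda_{T_1T_2}=-\lambda_{T_1}\lambda_{T_2}$. Thus every $\lambda_U$ has an odd winding number along some axis.

We may assume that $O$ is self-adjoint, and we centre the square on its support. Let $c_U(\theta)=\Tr(P_\theta OU)$, so that $c_U^2=|c_U|^2\lambda_U$. If $c_U$ had no zero, then $\lambda_U=(c_U/|c_U|)^2$ would have only even winding numbers. So $c_U$ vanishes for some $\theta$.

Next, define
\[
O_U=\frac14\sum_{R\in\{1,T_1,T_2,T_1T_2\}}\pm ROR^*,
\]
with the sign $+$ if $R$ commutes with $U$ on the ground space, and $-$ otherwise. This operator is supported far from the seams, and so it is independent of $\theta$. The signed average extracts one Pauli component of $P_\theta OP_\theta$, whence
\[
\Tr\big((P_\theta O_U)^2\big)=\tfrac12|c_U(\theta)|^2 .
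\]
By \eqref{flat} with $n=2$, this quantity is constant up to $\err$. As it vanishes somewhere, $c_U=\err$ everywhere. All three traceless components of $P_\theta OP_\theta$ are therefore $\err$.

Finally, $T_1$ transports the charge of one column across the boundary of a half torus. Its index \cite[Section~5.2]{BBDF} is, up to sign, the expectation of that charge in the state $P_\theta/2$. By translation invariance this is $N/L=\alpha L/2\in\frac12+\Z$, which completes the proof of Theorem~\ref{thm:hall}. \qed

\appendix

\section{The one-particle problem}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
By \eqref{repro}, $\alpha\sum_{x\in\Lambda}|f(x)|^2=\langle f,\Sigma f\rangle_{L^2(\T)}$ for $f\in\hh$, where $\Sigma$ acts by integration over $\C$ against
\[
\Sigma(z,w)=\alpha\sum_{x\in\LL}k(z,x)k(x,w).
\]
This is a Riemann sum of mesh $a$ for $k(z,w)$. The summand has modulus $e^{-|z-w|^2/4-|x-(z+w)/2|^2}$, and its logarithmic gradient in $x$ is at most $C(|x-z|+|x-w|)$. Hence
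\[
|\Sigma(z,w)-k(z,w)|\leq Ca\,e^{-|z-w|^2/8}.
\]
By the Schur test, $\|\Sigma-1\|\leq Ca$ on $\hh$, so the lattice sum defines a norm. The substitution $z\mapsto\sqrt2z$ turns a product of two elements of $\hh$ into a Landau function for the flux $2\alpha$. The same estimate then gives the last claim of the lemma.

The reproducing kernel $K$ is the integral kernel on $\T$ of $\Sigma^{-1}$, extended by zero on the orthogonal complement of $\hh$. By the Neumann series, it is the periodization, with unimodular phases, of $k+\sum_{n\geq1}(k-\Sigma)^{*n}$, where $*$ denotes composition of kernels on $\C$. The $n$-th term is at most $(Ca)^ne^{-|z-w|}$. If $w-z\in[-\ell/2,\ell/2]^2$, all other periodic images lie at distance at least $\max(|z-w|,\ell/2)$. Together they contribute at most $Ce^{-\ell/4}e^{-|z-w|/2}$. This proves \eqref{K}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:band}]
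Perelomov's identity \cite{Perelomov} states that
\[
\sum_{m\in\Z+i\Z}\epsilon(m)e^{-\pi|m|^2/2}F(m)=0
\]
for every polynomial $F$. By Cauchy's estimates it extends to entire functions with $|F(m)|\leq Ce^{\pi\alpha|m|^2/2}$ on $\C$. For a bounded Landau function $f$, it says that $(tf)(0)=0$. By magnetic translation, $tf=0$ on all of $\LL$. This is the observation of \cite{KM}, and it gives $t_\theta\Pi=0$.

Let $a'=\sqrt{\pi(1-\alpha)}$. Since $\epsilon(m-m')=\epsilon(m)\epsilon(m')(-1)^{\im(m\bar m')}$, the kernel of \eqref{hop} is
\[
t(am,am')=\epsilon(m)\epsilon(m')\,\overline{k(a'm,a'm')}.
\]
As $L$ is even, $t_\theta$ is therefore antiunitarily equivalent to $RR^*$. Here $R$ restricts the Landau functions of a torus with $(1-\alpha)L^2$ flux quanta, in the continuum norm, to the lattice $a'(\Z+i\Z)$.

Because $a'^2<\pi$, the sampling theorem \cite{SW} provides $\Delta>0$ such that
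\[
\sum_m|f(a'm)|^2\geq\Delta\int_\C|f|^2\dd z
\]
for all square integrable Landau functions. The same bound holds on the torus. Indeed, apply it to $\int_{|w|<r}k(\cdot,w)f(w)\dd w$, divide by $r^2$, and let $r\to\infty$.

Thus $R^*R\geq\Delta$. So $t_\theta$ has rank $(1-\alpha)L^2$, and its non-zero eigenvalues are at least $\Delta$. Its kernel has dimension $\alpha L^2=\dim\hh$, and hence equals the range of $\Pi$.
\end{proof}

\end{document}
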